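\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\adj}{\mathbin{-}}

\title{Euclidean 2-Opt is PLS-Complete \\ in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that finding a 2-optimal traveling salesman tour is PLS-complete for points in a Euclidean space of fixed dimension. In the same dimension, the result holds for $k$-opt for every fixed $k\ge2$. The dimension is a large absolute constant, and our proof does not cover the plane.
\end{abstract}

\section{Introduction}

A tour is \emph{$k$-optimal} if no exchange of at most $k$ edges shortens it. Several papers have studied how long the $k$-opt heuristic takes to reach such a tour. Englert, R\"oglin, and V\"ocking~\cite{ERV} showed that 2-opt can take exponentially many steps in the Euclidean plane. For general metrics, Heimann, Hoang, and Hougardy~\cite{HHH24,HHH25,HHH26} showed that every pivot rule can be slow, most recently for $k=2$. These bounds do not prevent some other algorithm from finding a 2-optimal tour quickly.

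The standard evidence against such an algorithm is completeness for the class PLS~\cite{JPY}. Krentel~\cite{Krentel} proved it for $k$-opt with a very large $k$, Papadimitriou~\cite{Pap} for a variant of Lin--Kernighan, and Heimann, Hoang, and Hougardy~\cite{HHH24} for $k\ge17$. These reductions use abstract edge weights. Englert, R\"oglin, and V\"ocking~\cite{ERV} raise two questions: whether the hardness survives in the Euclidean metric, and whether it holds for 2-opt.

We answer both at once. There is an absolute constant $d$ such that, for every fixed $k\ge2$, finding a $k$-optimal tour of points in $\mathbb R^d$ is PLS-complete (Theorem~\ref{t:main}). By contrast, a tour within a factor $1+\varepsilon$ of the shortest can be found in polynomial time in every fixed dimension~\cite{Arora}.

Fixing the dimension is a real restriction. If it may grow, one can encode arbitrary weights by perturbing a regular simplex. In fixed dimension, only boundedly many points can be nearly equidistant. A tour may then contain stray edges of many different lengths, and a move that repairs a gadget may create an edge longer than both edges it deletes. We overcome this in two steps. First we build gadgets that live on a grid and repair themselves using only constantly many levels of weight. Then we embed the grid so that every triangle inequality has nearly a full unit of slack, which pays for the repairs.

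\paragraph{Related methods and sources.}
Our Door gadget resembles, and is named after, one that Aloupis, Demaine, Guo, and Viglietta~\cite{ADGV} used for video games. They fix a framework of variables and a check path, and realize it with local gadgets. Their Door gadget lets separate passages of one walk share a bit without leakage between the passages. Here the walk is the tour, and a Door is a vertex that can sit in either of two passages. A local optimum need not be reachable from any intended start, so our gadgets must also remove leakage that is already present.

We borrow several ideas from other work. Steering a local search with lightly weighted circuits goes back to~\cite{Krentel,SY,ET}. Our gates resemble the vertices of constraint logic~\cite{HD}. The orientation argument in Lemma~\ref{l:straight} is familiar from sorting by reversals~\cite{HP}. Lemma~\ref{l:helix} is a version of the quasi-helices of Kahane~\cite{Kahane} and Assouad~\cite{Assouad}, which we reprove in order to compute it. The only result we use without proof is that the following problem is PLS-complete~\cite{JPY}: given circuits $S\colon\{0,1\}^n\to\{0,1\}^n$ and $V\colon\{0,1\}^n\to\{0,1\}^m$, find $y$ with $V(S(y))\le V(y)$, where values are read as binary numbers.

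\paragraph{Membership in PLS.}
Points have integer coordinates, written in binary, and lengths are exact. An exchange of at most $k$ edges changes the length by a signed sum of at most $2k$ square roots of integers. This is an algebraic integer of degree at most $4^k$. If it is nonzero, its norm is at least $1$ in absolute value, so the sum itself is at least $(2k\ell)^{-4^k}$ in absolute value, where $\ell\ge1$ bounds all distances. For fixed $k$, polynomially many bits of each distance therefore suffice to recognize improving exchanges, and to define an integer cost that each of them lowers.

\paragraph{Scope.}
We call a search problem PLS-hard if the problem above reduces to it by polynomial-time maps on instances and on solutions. We do not claim that our reduction is tight in the sense of~\cite{SY}. We have not tried to optimize $d$, and small dimensions are not settled here.

\paragraph{Organization.}
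Section~\ref{s:framework} presents a framework of guarded circuits and proves it PLS-hard. Section~\ref{s:profit} implements the framework with gadgets made of tour edges. Section~\ref{s:euclid} places the gadgets in $\mathbb R^d$. Throughout, $[P]$ is $1$ if $P$ holds and $0$ otherwise, and grid distances are in $\ell_1$ unless marked otherwise.

\section{Framework for Local Search}\label{s:framework}

\subsection{Guarded circuits}

A \emph{guarded circuit} is an acyclic network of gates and wires. Each wire $w$ leaves a gate, called its \emph{tail}, and carries a bit $x_w$. Each wire is either \emph{strong} or \emph{weak}.

\paragraph{Gates.}
A gate has a \emph{main} wire $c$ and one or two \emph{side} wires $a,b$. It gives every outgoing wire $w$ a \emph{guard} $\gamma_w$.
\begin{center}
\begin{tabular}{llll}
Gate & Inputs & Outputs & Guards\\\hline
And & $a,b$ & $c$ & $\gamma_c=x_a\wedge x_b$\\
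Or & $a,b$ & $c$ & $\gamma_c=x_a\vee x_b$\\
Fork & $c$ & $a$, and possibly $b$ & $\gamma_a=\gamma_b=x_c$\\
Not & $c$ (strong) & $a$ & $\gamma_a=\neg x_c$\\
Variable & none & $c,a$ (both weak) & $\gamma_c=1$, \ $\gamma_a=\neg x_c$
\end{tabular}
\end{center}

\paragraph{Steering and priorities.}
Each weak wire has two private strong \emph{steering wires}, which end at it. Every other wire ends at a gate. The circuit comes with a linear \emph{priority order} on a set of symbols: one symbol $w$ for each wire, and a second symbol $w^*$ for each weak wire. A wire must come after the wires that its guard reads. The symbol $w^*$ must come after $w$ and after the steering wires of $w$.

\paragraph{Stability.}
An assignment $x$ is \emph{stable} if the following hold.
\begin{enumerate}
\item[(S1)] Every wire satisfies $x_w\le\gamma_w$.
\item[(S2)] Every strong wire satisfies $x_w=\gamma_w$.
\item[(S3)] If both steering wires of a weak wire $w$ carry $s\ne x_w$, then changing $x_w$ to $s$ would violate (S1) at some wire that precedes $w^*$, possibly $w$ itself.
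\end{enumerate}
Thus a strong wire computes its guard, while a weak wire follows its steering unless a more important guard prevents it.

\paragraph{Locality.}
A circuit is \emph{$C$-local} if its gates are placed in a polynomial-size box of $\mathbb Z^2$, with at most $C$ gates per point, as follows. The tail of each wire is within distance $C$ of the gate that the wire enters, or of the tail of the wire that it steers.

\subsection{PLS-hardness}

\begin{theorem}\label{t:circuit}
For some constant $C$, it is PLS-hard to find a stable assignment of a $C$-local guarded circuit.
\end{theorem}

\begin{proof}
Let $S$ and $V$ be given. We build a \emph{level} for each $j=1,\dots,m$. Level $j$ has a \emph{token} $t_j$, which can be raised only by exhibiting a string $y$ with
\begin{equation}\label{e:test}
V(y)\ \ge\ t_1\cdots t_{j-1}10\cdots0 \qquad\text{(an $m$-bit number).}
\end{equation}
The wires fall into the following groups.

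\paragraph{Rails $\mathcal R_j$ (weak).}
For each $i\le n$ there is a Variable gate. Its main and side outputs are the \emph{rails} $R_{j,i,1}$ and $R_{j,i,0}$. Each rail ends at a Fork with one output in $\mathcal C_j$ and one in $\mathcal E$. Let $r_{j,i,b}$ be the bit that $R_{j,i,b}$ delivers to its Fork. The rails \emph{spell} $y$ if $r_{j,i,b}=[y_i=b]$ for all $i$ and $b$.

\paragraph{Check $\mathcal C_j$ (weak).}
This is a circuit of And, Or, and Fork gates. It reads the rails of level $j$, and strong wires carrying $t_h$ and $\neg t_h$ for $h<j$. Its accepting output computes $\bigwedge_i(r_{j,i,0}\vee r_{j,i,1})\wedge\varphi_j$, where $\varphi_j$ tests~\eqref{e:test} whenever the rails spell $y$. It also outputs a copy of each $r_{j,i,1}$.

\paragraph{Token $\mathcal T_j$ (strong).}
The token $t_j$ copies the accepting output through a Fork. The wire $o_{j,i}$ is the And of $t_j$ and the copy of $r_{j,i,1}$. Further Fork and Not gates distribute these signals and their negations.

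\paragraph{Advice $\mathcal A$ (strong).}
Let $y^\circ=(o_{j,1},\dots,o_{j,n})$ for the last $j$ with $t_j=1$, and let $y^\circ=0^n$ if there is no such $j$. This group computes $\hat y=S(y^\circ)$, and steers each rail $R_{j,i,b}$ with $[\hat y_i=b]$.

\paragraph{Enable $\mathcal E$ (strong).}
This group computes $e_j=t_j\vee\bigwedge_i r_{j,i,\hat y_i}$, and steers every wire of $\mathcal C_j$ with $e_j$.

\paragraph{Priorities.}
The order is
\[
\mathcal R_1,\mathcal C_1,\mathcal T_1,\ \dots,\ \mathcal R_m,\mathcal C_m,\mathcal T_m,\ \mathcal A,\ \mathcal R^*,\ \mathcal E,\ \mathcal C^*.
\]
Here $\mathcal R^*$ and $\mathcal C^*$ hold the starred symbols of all rail wires and all check wires, respectively. Within a group, each wire follows those that its guard reads.

\paragraph{Layout.}
For the moment, give each weak wire just one steering wire, and regard it as ending at the tail of the weak wire. Every gate then meets at most five wires. Put gate number $u$ at $(u,0)$. Route wire number $e$ up from its tail to row $e$, along that row, and down to its other end. Each grid point lies on boundedly many routes.

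Cut each wire into unit segments by putting a one-output Fork at every interior point of its route. For each original weak wire, prolong its steering wire along the route of the weak wire by a chain of Forks, and branch off two steering wires for each segment. New wires inherit the group and the strength of the wire they came from. The result is $C$-local for an absolute constant $C$. It still fits the description above, with each rail now a path of weak wires.

\paragraph{Correctness.}
Fix a stable assignment. By (S2), the strong groups compute the stated functions. By (S1), $r_{j,i,0}$ and $r_{j,i,1}$ are never both $1$. If $e_j=1$, then every wire of $\mathcal C_j$ equals its guard: this follows from (S3), because no guard negates such a wire.

Suppose that $t_j=1$. Then $e_j=1$ and the check accepts. So the rails spell a string satisfying~\eqref{e:test}, and this string is $(o_{j,1},\dots,o_{j,n})$. It follows that $V(y^\circ)\ge t_1\cdots t_m$, which is also trivially true if all tokens are $0$.

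Suppose instead that $t_j=0$. We claim that $e_j=1$. If not, we apply (S3) three times.
\begin{itemize}
\item All wires of $\mathcal C_j$ carry $0$. Otherwise take the last one that carries $1$. Its readers lie in $\mathcal C_j$, or are $t_j$ or some $o_{j,i}$. They all carry $0$, so it could be lowered.
\item All wires of $R_{j,i,1-\hat y_i}$ carry $0$. Otherwise take the last one that carries $1$. Each of its positive readers either carries $0$ or lies in $\mathcal E$, which comes after $\mathcal R^*$. So it could be lowered.
\item All wires of $R_{j,i,\hat y_i}$ carry $1$. Otherwise the first one that carries $0$ could be raised, since the opposite rail is $0$ throughout.
\end{itemize}
The last item gives $e_j=1$, proving the claim. Since $t_j=0$, the rails therefore spell $\hat y$, and the check rejects. Hence $\hat y$ fails~\eqref{e:test} at every level with $t_j=0$.

If $V(\hat y)>t_1\cdots t_m$, then the first bit $j$ at which these numbers differ has $t_j=0$, and $\hat y$ satisfies~\eqref{e:test} there. This is impossible, so $V(S(y^\circ))\le t_1\cdots t_m\le V(y^\circ)$.
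\end{proof}

\begin{remark}
The framework also strengthens a result of Scheder and Tantow~\cite{ST}. They prove that local search by single flips is PLS-complete for lexicographically weighted clauses of width four. Width three suffices. In priority order, replace $w$ by clauses expressing $x_w\le\gamma_w$, followed by the clause $(x_w)$ if $w$ is strong. Replace $w^*$ by two clauses equating $x_w$ with one of its steering wires. If (S1), (S2), or (S3) is the first condition to fail, and it fails at $w$, then flipping $x_w$ is an improvement.
\end{remark}

\section{Tours with Profits}\label{s:profit}

We next turn circuits into tours, for now without geometry. A \emph{profit instance} consists of a graph $H$, a rational profit $p(e)$ for each edge, and a rational \emph{margin} $\theta\in(0,\frac12]$. Pairs of vertices that are not edges of $H$ have profit $0$. A tour is any cyclic order of the vertices. It is \emph{settled} if
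\begin{enumerate}
\item[(T1)] no 2-opt move raises its profit by $\frac12$ or more, and
\item[(T2)] no 2-opt move whose four edges all lie in $H$ raises its profit by $\theta$ or more.
\end{enumerate}
The instance is \emph{$C$-local} if $H$ has maximum degree at most $C$, its profits lie in $[\frac12,C]$, and its vertices are placed in a polynomial-size box of $\mathbb Z^2$, with at most $C$ per point and with adjacent vertices within distance $C$.

Give the tour a direction. A \emph{port} is a vertex together with one of its two tour edges. Its \emph{sign} is positive if that edge leaves the vertex, and negative otherwise. Let $(u,uu')$ and $(v,vv')$ be ports of equal sign, where $u\ne v$ and $uv$ is not a tour edge. Replacing $uu',vv'$ by $uv,u'v'$ is a 2-opt move, which we call \emph{joining} the two ports.

\begin{theorem}\label{t:profit}
For some constant $C$, it is PLS-hard to find a settled tour of a $C$-local profit instance.
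\end{theorem}

The proof reduces from Theorem~\ref{t:circuit} and occupies the rest of this section. Each edge of $H$ gets a positive integer \emph{coarse profit} and a \emph{cost} $c(e)$ with $|c(e)|\le10^T$, where $T$ is defined in Section~\ref{s:logic}. We set
\[
p(e)=(\text{coarse profit of }e)-10^{-T-1}c(e),\qquad \theta=\tfrac12\,10^{-T-1}.
\]
In a settled tour, then, no move raises the coarse profit. Moreover, no move within $H$ keeps the coarse profit and lowers the cost by $\frac12$ or more.

\subsection{Gadgets}

\paragraph{Block.}
A Block has eight vertices, divided into two \emph{cells}. The four vertices of a cell are named $(\sigma,\lambda)\in\{0,1\}^2$, and two with the same $\sigma$ form a \emph{pair}. The coarse profit is $10^{11}$ within a pair, $10^{10}$ between the two pairs of a cell, and $10^9$ between the two cells. Every other coarse profit will be at most $2\cdot10^8$.

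\paragraph{Door.}
A Door has one vertex $\kappa$ of its own, the \emph{key}, and two \emph{slots}. A slot consists of two cells, called its \emph{ends}. The four ends of a Door belong to four different Blocks. The tour is meant to pass from one end of each slot to the other, visiting the key in one of the two slots.

\paragraph{Wire.}
Each wire gets a \emph{tail Block}, a \emph{head Block}, and a Door called its \emph{repeater}. The \emph{tail slot} of the repeater contains one cell of the tail Block, and its \emph{head slot} contains one cell of the head Block. Call the other cells of these two Blocks \emph{free}. If the wire is strong, each slot is completed by a cell of a new \emph{dummy} Block. If it is weak, the two slots are completed by the free head cells of its two steering wires.

\paragraph{Gate.}
Each gate gets a Door. Its \emph{main slot} contains the appropriate free cell of the main wire, and a cell of a new dummy. Its \emph{side slot} contains the appropriate free cells of the side wires, with a new dummy if there is only one side wire. The second cell of any dummy is a \emph{dead end}.

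\paragraph{Threads and links.}
Place the vertices of each gate at that gate, and those of each wire at its tail. Gluing Blocks together at slots produces paths, which we call \emph{threads}. Indeed, walking away from a gate along a wire's Block, we reach a slot of the wire's repeater. After it comes a dummy, either at once or following the head Block of a steering wire. So each thread has at most six Blocks and runs between two dead ends.

Enclose everything in a rectangle with an even number of points on each side. At every point, add a thread consisting of one dummy with two dead ends. Direct each thread arbitrarily, and assign it to the position of its first Block. List the threads cyclically, following a Hamiltonian cycle of the rectangle. Between consecutive threads put a \emph{link}: every vertex of the last dead end of one thread has coarse profit $1$ with every vertex of the first dead end of the next.

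The Blocks now have a cyclic \emph{reference order}, and each has a \emph{reference direction}. In a Door, name the ends $o_1,i_1,o_2,i_2$ so that the reference order crosses slot $j$ from $o_j$ to $i_j$.

\paragraph{Profits of a Door.}
Repeaters of strong wires have \emph{rank} $1$, repeaters of weak wires have rank $2$, and gates have rank $3$. A repeater \emph{owns} the head Block of its wire, and a gate owns the dummy of its main slot. The cell of the owned Block that is not an end of the owner is its \emph{far cell}. Note that a far cell is either a dead end or an end of a Door of larger rank.

The \emph{members} of a Door are its key and its three ends outside the owned Block. For rank $t$, put $\mu=10^{10-3t}$ and $M=10\mu$. The \emph{edges of the Door} are the following.
\begin{itemize}
\item Two vertices in different members have coarse profit $2M$.
\item A vertex in a member and any vertex of the owned Block have coarse profit $M$.
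\end{itemize}
We subtract $\mu$ if the edge meets the far cell. We also subtract $\mu$ if it connects the Blocks of $o_1$ and $i_2$, or those of $o_2$ and $i_1$.

Two Blocks share at most one Door, and no Door edge connects two dead ends, so no edge is defined twice. All edges span a bounded distance, and each point holds boundedly many vertices. The instance is therefore $C$-local for an absolute constant $C$.

\subsection{Structure of a settled tour}

Fix a settled tour.

\begin{lemma}\label{l:block}
Every pair, cell, and Block is visited consecutively.
\end{lemma}
\begin{proof}
Proceed from small sets to large. Each set consists of two halves, which by induction are paths of the tour. If no tour edge connects the halves, join their positive ports. Both deleted edges leave the set, so each has at most a fifth of the coarse profit of the new edge between the halves. The move would raise the coarse profit.
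\end{proof}

Each Block thus has two ports whose edges leave it, one in each cell, and they have opposite signs. We use the name of an end also for its port and for the vertex of that port.

\begin{lemma}\label{l:door}
The tour uses exactly three edges of each Door. None meets the far cell, and they form one of four patterns:
\begin{center}
\begin{tabular}{lll}
straight: & $o_1\adj\kappa\adj i_1$ and $o_2\adj i_2$; & $o_1\adj i_1$ and $o_2\adj\kappa\adj i_2$;\\
twisted: & $o_1\adj o_2$ and $i_1\adj\kappa\adj i_2$; & $o_1\adj\kappa\adj o_2$ and $i_1\adj i_2$.
\end{tabular}
\end{center}
\end{lemma}
\begin{proof}
We use induction on the rank. The members have five ports, two of them at the key, and the owned Block has two more. Call one of these seven ports \emph{busy} if its edge is an edge of the Door, and \emph{idle} otherwise. By induction, no edge of a Door of smaller rank occurs at these ports. So an idle port has coarse profit at most $\mu/10$.

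Consequently, each of the following joins would raise the coarse profit, by at least $M-3\mu$:
\begin{enumerate}
\item[(a)] two idle member ports;
\item[(b)] an idle member port and an idle port of the owned Block;
\item[(c)] an idle member port and a member port that is attached to the owned Block.
\end{enumerate}
Each is a legal move whenever the signs agree. Indeed, the two ports of the key have opposite signs, and in no case can the two vertices already be adjacent. So in each case the signs must differ.

Suppose a member port $u$ is idle. Let $b$ be the port of the owned Block with the sign of $u$, and let $b'$ be the other one. By (b), $b$ is busy. If $b'$ were busy, its partner would have the sign of $u$, contrary to (c). So $b'$ is idle, and by (b) all idle member ports have the sign of $u$. One member port is attached to $b$, and the other busy member ports are attached to each other. The number of idle member ports is therefore even, and so at least two. This contradicts (a).

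Hence all five member ports are busy. By parity, exactly one is attached to the owned Block. If it were attached to the far cell, reversing that Block would gain at least $\mu-\mu/10$.

So two ends are adjacent, and the other two are adjacent to the key. It remains to exclude that the adjacent ends are $o_1,i_2$ or $o_2,i_1$. In that case, join the positive one of them with the positive one of the other two ends. This produces one of the four listed patterns and gains $\mu$.
\end{proof}

\paragraph{Costs of a Door.}
All four patterns have coarse profit $5M$. Section~\ref{s:logic} assigns integer costs in $[0,10^T/4]$ to the edges that can occur in straight patterns. We derive the costs of the twisted edges from these. For any choice of one vertex in each end, put
\[
\alpha=c(o_1,i_1)-c(i_1,\kappa)+c(o_2,\kappa),\qquad
\beta=c(o_2,i_2)-c(i_2,\kappa)+c(o_1,\kappa),
\]
and define
\[
c(o_1,o_2)=\tfrac12+\min\Bigl\{\max_{i_1}\alpha,\ \max_{i_2}\beta\Bigr\}.
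\]
Each maximum ranges over the four vertices of an end. Define $c(i_1,i_2)$ in the same way, with the letters $o$ and $i$ exchanged. The remaining Door edges and the links have cost $0$.

Let $E_j$ be the cost of the straight pattern with the key in slot $j$. Let $F$ be the cost of the twisted pattern containing $o_1\adj o_2$. Then
\begin{equation}\label{e:twist}
F-E_2=c(o_1,o_2)-\alpha,\qquad F-E_1=c(o_1,o_2)-\beta .
\end{equation}
In particular, $F\ge\min(E_1,E_2)+\frac12$. The same bound holds for the other twisted pattern.

Consider a straight Door. We call moving its key to the other slot \emph{safe} if the slot being left has an end with this property: the move lowers the cost of the Door whichever vertex of that end is substituted for the current one.

\begin{lemma}\label{l:straight}
Every Door is straight, and no key has a safe move.
\end{lemma}
\begin{proof}
Call a Block \emph{forward} if the tour traverses it in its reference direction. Two Blocks that are consecutive in the reference order agree in this respect exactly when their facing ports have opposite signs. We show that they always do.

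At a link, facing ports of equal sign are not adjacent. By Lemma~\ref{l:door}, both of their edges then have profit $0$, so joining them would gain. At a slot of a straight Door, the signs are clearly opposite.

Now take a twisted Door. Here $o_1,o_2$ have opposite signs, and so do $i_1,i_2$. If the two ends of one slot have equal signs, then so do the two ends of the other. Joining $o_1$ with $i_1$ is then a legal move, as is joining $o_2$ with $i_2$. These moves lead to the two straight patterns, and one of them lowers the cost by at least $\frac12$. This is a contradiction.

We may therefore direct the tour so that all Blocks are forward. Then $o_1$ and $o_2$ are both positive in every Door, so no Door is twisted.

Finally, suppose the key is in slot $1$ and $E_2\le E_1-1$ for every choice of $i_1$. By~\eqref{e:twist}, $E_2-E_1=\alpha-\beta$. So $\max_{i_1}\alpha\le\beta-1$, and hence $F\le E_1-\frac12$. Joining $o_1$ with $o_2$ is then an improving move, a contradiction. The other cases follow by exchanging the slots, or the letters $o$ and $i$.
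\end{proof}

\subsection{Simulating the circuit}\label{s:logic}

\paragraph{Bits and lamps.}
The path through a cell runs from its \emph{outer} vertex, which is the port, to its \emph{inner} vertex, which is adjacent to the other cell. These two vertices lie in different pairs. The \emph{bit} of the cell is the $\sigma$ of its outer vertex. Its outer and inner \emph{lamps} are the $\lambda$ of its outer and inner vertices. Reversing a pair toggles one lamp. Reversing the cell toggles its bit and exchanges its lamps. In the Blocks of wires, both moves stay within $H$ and preserve the coarse profit.

\paragraph{Nodes.}
Each wire has five bits, called \emph{nodes}, listed from tail to head. Nodes $z_1,z_2$ are the cells of its tail Block, $z_3$ is its repeater, and $z_4,z_5$ are the cells of its head Block. We set $z_3=1$ when the key is in the tail slot.

Each gate has a node $g$. For an And gate, $g=1$ means that the key is in the side slot. For every other gate, it means that the key is in the main slot. We count $g$ as an extra node of the main wire: its first node if the wire leaves the gate, and its last node if the wire enters it.

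The guard of a node is the preceding node of its wire. For the first node of $w$, the guard is $\gamma_w$, evaluated on the last nodes of the input wires. For the side wire of a Variable gate, it is $\neg g$.

\paragraph{Terms.}
The cost is a weighted sum of \emph{terms} of three kinds.
\begin{itemize}
\item Every node $z$ has a \emph{guard term} $G_z=[z=1\text{ and its guard is }0]$. As an exception, for the node $g$ of an And gate, $G_g$ is $g$ times the number of inputs equal to $0$.
\item Each Block of a weak wire has four \emph{lamp terms}. Number its lamps $\ell_1,\dots,\ell_4$, starting at the repeater. Let $s$ be the last node of the steering wire in the same slot. The terms are
\[
L_1=[\text{the key is not in this slot}]\,[\ell_1\ne s],\qquad L_r=[\ell_r\ne\ell_{r-1}]\quad(r=2,3,4).
\]
\item Every node $z$ has a \emph{wish term} $W_z=[z\ne\text{its wish}]$. On a strong wire, all wishes are $1$. On a weak wire, the wish of $z_3$ is the steering node in the tail slot. The wish of a cell is its inner lamp, and the wish of $g$ is the outer lamp of the wire's cell in the main slot.
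\end{itemize}

We list the terms by expanding the symbols of the priority order. A strong wire becomes $G_z,W_z$ for each of its nodes in turn. A weak wire becomes its guard terms in turn. The symbol $w^*$ becomes $W_{z_3}$, then $L_1,\dots,L_4$ for each of the two Blocks, then the remaining wish terms of $w$. Let $T$ be the number of terms, and give the $j$th term weight $10^{T-j}$. Terms take values in $\{0,1,2\}$. So a change lowers the weighted sum whenever the first term that it alters decreases. We call such a change \emph{good}.

\paragraph{Charging terms to edges.}
The edge between the two pairs of a cell reveals whether the lamps of the cell differ, so it carries $L_2$ or $L_4$. The edge between the two cells of a Block reveals both bits and both inner lamps. It carries $L_3$, both wish terms, and the guard term of the later cell.

Every other term depends only on the position of one key and on the two ends of one slot of its Door. When the key is elsewhere, the edge between these ends carries the term. When the key is in the slot, the term must be split between the two edges at the key. This is possible because it is then a sum of functions of single ends: $L_1$ vanishes, $G_g$ vanishes for an Or gate, and $G_g$ is such a sum for an And gate. The other terms read at most one end.

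This defines all remaining costs, as integers in $[0,10^T/4]$. A settled tour admits no good reversal of a pair or cell of a wire. By Lemma~\ref{l:straight}, it also admits no good key move that is safe.

\begin{lemma}\label{l:stable}
On each wire all nodes are equal, and these common values form a stable assignment.
\end{lemma}
\begin{proof}
In each step we show that a failure yields a good change. We check at the end that the key moves among these changes are safe.

\emph{Step 1: all guard terms vanish.} No term before $G_z$ involves $z$, or the lamps of $z$ if it is a cell. So if $G_z>0$, lowering $z$ is good. In particular, the nodes along any wire are nonincreasing.

\emph{Step 2: a node of a strong wire equals its guard.} If $z=0$ and its guard is $1$, then raising $z$ leaves $G_z$ at $0$ and lowers the next term $W_z$.

\emph{Step 3: lamps relay the steering.} Take a Block of a weak wire whose repeater slot does not contain the key. Its four lamps equal the steering node of that slot. Otherwise, toggling the first lamp that differs from its predecessor is good.

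\emph{Step 4: weak wires.} Let $w$ be weak, and let $s$ be the steering node in its tail slot. Assume that the other steering node is also $s$. This always holds in the circuits of Theorem~\ref{t:circuit}, by Step~2, since both are copies of one strong signal.

Suppose that some node of $w$ differs from $s$. If $s=1$, let $z$ be the first node equal to $0$. If $s=0$, let $z$ be the last node equal to $1$. When $z$ precedes $z_3$ we have $z_3=0$, and when $z$ follows $z_3$ we have $z_3=1$. So by Step~3, the wish of $z$ is $s$, and if $z$ is a cell then its two lamps agree.

Setting $z$ to $s$ thus lowers $W_z$. It alters no lamp term, except that $z_3$ may alter the later terms $L_1$. The change is therefore good, unless it raises a guard term that precedes the terms of $w^*$.

If the nodes of $w$ are not all equal, the change raises no guard term. For $s=1$, the node $z$ is not first, so its guard is $1$ and no guard negates it. For $s=0$, the node $z$ is not last, and its successor is $0$. Hence all nodes of $w$ are equal.

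Thus every wire has a common value. Steps~1 and~2 give (S1) and (S2). If the value of $w$ differs from $s$, the change above must raise a guard term of some wire preceding $w^*$. Changing $x_w$ to $s$ would violate (S1) at that wire, which gives (S3).

\emph{Safety.} If the slot being left contains a dummy, we vary the dummy, on which no term depends. The remaining cases are these.
\begin{itemize}
\item A weak repeater is lowered in Step~1, or raised in Step~4. Vary the steering end of the slot being left. This affects only terms after $G_{z_3}$ in the first case, and after $W_{z_3}$ in the second.
\item A weak repeater is lowered in Step~4. Vary the end $z_2$. This affects $G_{z_3}$, which the move can only lower, and $L_1$, which comes after $W_{z_3}$.
\item The node of an And gate is lowered. The move can only lower $G_g$. In Step~1, keep an input equal to $0$ fixed and vary the other. In Step~4, vary either input.
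\item The node of an Or gate is raised. Keep an input equal to $1$ fixed and vary the other.
\item The node of a Fork is raised. The move can only lower the terms of the side slot, so vary either end.
\end{itemize}
In every case the move stays good under the substitution, so it is safe.
\end{proof}

The stable assignment can be read from the tour in polynomial time. This proves Theorem~\ref{t:profit}.

\section{Euclidean Space}\label{s:euclid}

We would like the distance between $u$ and $v$ to be $1$ minus a small multiple of $p(uv)$. In fixed dimension this is impossible, but it is enough to achieve it up to an added pseudometric that is tiny on the edges of $H$. The main ingredient is a curve along which squared distance grows almost linearly.

\begin{lemma}\label{l:helix}
For every $\delta>0$ there is a $d_0$ with the following property. For every power of two $N$, there is a map $h\colon\{0,\dots,N-1\}\to\mathbb R^{d_0}$ such that
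\[
(1-\delta)|s-t|\le\|h(s)-h(t)\|^2\le(1+\delta)|s-t|\qquad\text{for all }s,t.
\]
It can be computed in time polynomial in $N$ and the number of bits of precision.
\end{lemma}
\begin{proof}
Expand the indicator function of $[0,t)$ in the orthonormal Haar basis on $[0,N)$. Fix an integer $q\ge1$. Give the coefficient of the constant function a coordinate of its own. Add the coefficient of the interval $[i2^j,(i+1)2^j)$ into the coordinate numbered $(j\bmod(2q+1),\ i\bmod 2^{q+1})$. Let $h(t)$ be the resulting folded vector.

For $r=t-s>0$, the vector $h(t)-h(s)$ is the folded expansion of the indicator of $[s,t)$, whose norm before folding is $\sqrt r$. At scale $j$, only the intervals containing $s$ or $t$ can have nonzero coefficients. Each of these is at most
\[
2^{-j/2}\min(r,2^j)=\sqrt r\,2^{-|j-\log_2r|/2}
\]
in absolute value.

Consider the scales with $|j-\log_2r|\le q$. They are distinct modulo $2q+1$, and at each of them the two indices differ by at most $2^q+1<2^{q+1}$. So folding preserves the norm of this part of the expansion, taken together with the constant coefficient. The rest has $\ell_1$-norm at most $14\cdot2^{-q/2}\sqrt r$, both before and after folding. Hence $\|h(t)-h(s)\|$ differs from $\sqrt r$ by at most $28\cdot2^{-q/2}\sqrt r$. It suffices to take $q$ large.
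\end{proof}

\begin{lemma}\label{l:embed}
For every $C\ge1$ there is a $d$ with the following property. The vertices of any $C$-local profit instance can be mapped in polynomial time to distinct points of $\mathbb Z^d$, so that every 2-optimal Euclidean tour is settled.
\end{lemma}
\begin{proof}
Fix the constants
\[
\rho=\frac1{4C^2},\qquad \eta=\frac\rho{100},\qquad \varepsilon=\frac\eta C,\qquad \delta=\frac\eta6,\qquad R=\frac3{\varepsilon\eta}.
\]
Translate the box so that its coordinates lie in the domain of the map $h$ from Lemma~\ref{l:helix}.

\paragraph{The pseudometric.}
For vertices $u,v$ at grid points $x,y$, put $a=\varepsilon\|x-y\|_1$ and $b=\varepsilon\|x-y\|_2$, and define
\[
D(u,v)=\sqrt{1+2a+b^2}-1 .
\]
Then $a/\sqrt2\le b\le D\le a$. In particular, $D\le\eta$ on the edges of $H$.

The function $D$ satisfies the triangle inequality. Indeed, if primes mark the other two sides of a triangle, then $a\le a'+a''$ and $b\le b'+b''$. Therefore
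\[
1+2a+b^2\le(1+D')^2+(1+D'')^2-1+2b'b''\le(1+D'+D'')^2 .
\]

\paragraph{Global coordinates.}
For a vertex $v$ at $x=(x_1,x_2)$, let
\[
\Phi(v)=\bigl(\varepsilon x,\ \sqrt{2\varepsilon}\,h(x_1),\ \sqrt{2\varepsilon}\,h(x_2)\bigr),
\]
and write $B(u,v)=\|\Phi(u)-\Phi(v)\|^2$. Then $|B-(2a+b^2)|\le2a\delta$. On the edges of $H$, this gives $B\le3\eta$.

\paragraph{Local coordinates.}
For each edge $e$ of $H$, put
\[
\tau_e=\tfrac12\bigl(1+B(e)-(1-\rho p(e))^2\bigr).
\]
Then $0\le\tau_e\le2\rho C$, so the values $\tau_e$ at any one vertex sum to at most $\frac12$.

Color the vertices and edges of $H$ so that two distinct objects get different colors whenever they contain vertices within grid distance $R$. By locality, greedy coloring uses a number of colors that depends only on $C$. The vector $\Psi(v)$ has one coordinate per color. It has the entry $\sqrt{\tau_e}$ at the color of each edge $e\ni v$, the entry $(\frac12-\sum_{e\ni v}\tau_e)^{1/2}$ at the color of $v$, and zeros elsewhere.

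These vectors are nonnegative and have squared norm $\frac12$. For $u\ne v$, the quantity $\|\Psi(u)-\Psi(v)\|^2$ therefore equals $1-2\tau_{uv}$ if $uv$ is an edge of $H$. It equals $1$ for any other pair within grid distance $R$, and it always lies in $[0,1]$.

\paragraph{Distances.}
Place $v$ at $(\Phi(v),\Psi(v))$. The dimension depends only on $C$. An edge of $H$ has length exactly $1-\rho p(e)$.

For any other pair, the squared length differs from $(1+D)^2$ by at most $2a\delta$, plus at most $1$ more if $a>\varepsilon R$. Dividing by $1+D\ge a/\sqrt2$, we see that the length differs from $1+D$ by at most $3\delta+1.5/(\varepsilon R)=\eta$.

Now round the coordinates to multiples of a power of $\frac12$, changing each length by at most $\min(\eta,\rho\theta/8)$. Polynomially many bits suffice. Every pair $u\ne v$ then has length
\begin{equation}\label{e:length}
1+D(u,v)-\rho\,p(uv)\pm2\eta .
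\end{equation}
In particular, the points are distinct.

\paragraph{Moves.}
Suppose that replacing $uu',vv'$ by $uv,u'v'$ raises the profit by at least $\frac12$. One of the new edges lies in $H$, and by symmetry we may assume it is $uv$. The triangle inequality gives
\[
D(u,v)+D(u',v')\le D(u,u')+D(v,v')+2\eta .
\]
By~\eqref{e:length}, the move shortens the tour by at least $\rho/2-10\eta>0$. So a 2-optimal tour satisfies (T1).

A move within $H$ that raises the profit by at least $\theta$ shortens the tour by at least $\rho\theta-4\rho\theta/8>0$. So a 2-optimal tour satisfies (T2) as well. Scaling the coordinates to integers completes the proof.
\end{proof}

\begin{theorem}\label{t:main}
There is an absolute constant $d$ such that, for every fixed $k\ge2$, it is PLS-complete to find a $k$-optimal Euclidean tour of a given set of points in $\mathbb Z^d$.
\end{theorem}
\begin{proof}
Every $k$-optimal tour is 2-optimal. Hardness therefore follows from Theorem~\ref{t:profit} and Lemma~\ref{l:embed}. We showed membership in PLS in the Introduction.
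\end{proof}

\paragraph{Other tour heuristics.}
The hardness holds in every dimension above $d$, and for any neighborhood that contains the 2-opt moves, such as 2.5-opt. Before scaling, each move used in Lemma~\ref{l:embed} saves at least $\rho\theta/2$. After a large enough scaling, the theorem therefore also holds under the common convention of rounding distances to the nearest integer.

\end{document}
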